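\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\BB}{\mathbf{B}}
\newcommand{\Ff}{\mathcal{F}}
\newcommand{\Ll}{\mathcal{L}}
\newcommand{\eps}{\epsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\sd}{\operatorname{sd}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\interior}{\operatorname{interior}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{idea}{Idea of the proof of Theorem~\ref{main}}

\title[Volume-preserving flow through collisions]{Uniqueness of volume-preserving mean curvature flow through collisions}
\author{Claude}
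\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that volume-preserving mean curvature flow in $\RR^{n+1}$, $n\ge 2$, has a unique continuation past a collision, provided the two sheets have nondegenerate contact and approach each other with positive speed. For generic initial data, every first singularity with bounded curvature is of this kind. Specifically, all flat flows coincide after the collision, they are immediately smooth again, and at time $t$ after contact the sheets are joined by a neck of radius comparable to $t^{1/3}$. No symmetry or convexity is assumed.
\end{abstract}

\maketitle

\section{Introduction}

Weak solutions of geometric flows are usually produced by compactness, and a compactness argument does not say whether different subsequences have different limits. For mean curvature flow, the comparison principle goes a long way toward answering that question. Here we consider a flow with no comparison principle, the volume-preserving mean curvature flow, in which the boundary of a region $E(t)\subseteq\RR^{n+1}$ moves with normal velocity
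\begin{equation}\label{vpmcf}
   V=\overline H(t)-H,
\end{equation}
where $\overline H$ is the average of the mean curvature $H$. Smooth solutions exist for a short time \cite{ES}, and convex ones exist forever \cite{Hui}. In general, however, two parts of the boundary can run into each other while the curvature remains bounded \cite{MS}. Such collisions are how droplets merge, and they have no counterpart in ordinary mean curvature flow.

To continue past singularities, Mugnai, Seis and Spadaro \cite{MSS} constructed \emph{flat flows}, which are subsequential limits of a minimizing movement scheme. Julin and Niinikoski \cite{JN1} proved that every flat flow agrees with the smooth solution up to the first singular time, and Laux \cite{Lau} proved the analogous statement for distributional solutions. There are also global results for convex and for star-shaped sets \cite{BCCN,KK,KKP}. None of these theorems gives uniqueness after a collision.

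Even when $\overline H$ is replaced by a prescribed forcing term, contact between two sheets can destroy uniqueness: the level set flow may fatten \cite{BP,Koo}. Fattening and non-fattening from singular, rotationally symmetric initial data are studied in \cite{MZ}. For flat flows with bounded forcing, tangent balls are known to become connected by a neck \cite{FJM,JN2}. Formal arguments predict that such a neck grows like $t^{1/3}$; see \cite{Kuc} and the recent matched asymptotics in \cite{Nev}. The volume constraint adds a further difficulty. The forcing term is now an unknown, it depends on what happens inside the neck, and for a flat flow it is only known to be square integrable in time. One is thus led to ask:
\begin{quote}
When two droplets collide, is their subsequent volume-preserving motion determined by the initial data?
\end{quote}
In this paper, we show that the answer is yes for generic collisions in $\RR^3$ and in all higher dimensions. We do not treat singularities at which the curvature blows up, degenerate collisions, or curves in the plane.

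\section{The main result}

We begin with some terminology. Throughout, $n\ge2$. A \textbf{region} is a compact subset of $\RR^{n+1}$ bounded by a smooth, closed, embedded hypersurface, not necessarily connected. We let $\nu$ be the outward unit normal, $A=D\nu$, and $H=\tr A$. If $\lambda$ is a continuous function of time, a \textbf{$\lambda$-flow} is a family of regions whose boundaries move with normal velocity $\lambda(t)-H$. The volume of a set $S$ is $|S|$, and for $d\ge0$ we write
\[
 S^{+d}=S\cup\{\dist(\cdot,S)<d\},\qquad S^{-d}=S\cap\{\dist(\cdot,S^c)\ge d\}.
\]

\begin{definition}\label{colliding}
Let $E_0$ be a compact set bounded by a smooth, closed, immersed hypersurface $M$. Let $P$ be the area of $M$, let $\lambda_0$ be the average of $H$ over $M$, and let $V_0=\lambda_0-H$. We say that $E_0$ is a \textbf{colliding region} if $M$ is embedded except at finitely many points $p$ (possibly none), at each of which the following hold.
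\begin{enumerate}
\item In suitable Euclidean coordinates $(x,y)\in\RR^n\times\RR$ centered at $p$, the set $E_0$ coincides near $p$ with $\{y\ge y_+(x)\}\cup\{y\le y_-(x)\}$, where $y_\pm(0)=0$, $Dy_\pm(0)=0$, and $D^2(y_+-y_-)(0)$ is positive definite.
\item If $p_+$ and $p_-$ are the two points of $M$ over $p$, then $V_0(p_+)+V_0(p_-)>0$.
\end{enumerate}
Such points $p$ are called \textbf{collision points}.
\end{definition}

The sum in (2) is the speed at which the two sheets approach each other. Two equal oblate ellipsoids of revolution touching at their poles form a colliding region. If we pull them slightly apart, we get a smooth region whose flow ends in a colliding region, and the same is then true for all nearby initial data.

We will prove uniqueness in a rather large class of weak solutions. Only the integral $\Lambda$ of the forcing term appears in the definition, and it is merely required to be continuous.

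\begin{definition}\label{weak}
A \textbf{weak solution} starting from $E_0$ consists of open sets $E_-(t)$, compact sets $E_+(t)\supseteq E_-(t)$, and a continuous function $\Lambda(t)$ such that $E_-(0)=\interior E_0$, $E_+(0)=E_0$, $\Lambda(0)=0$, and:
\begin{enumerate}
\item $|E_-(t)|\le|E_0|\le|E_+(t)|$ for all $t$.
\item Suppose that $t\in[t_0,t_1]\mapsto K(t)$ is a $\mu$-flow and that $d$ is a positive function on $[t_0,t_1]$ for which $d(t)-\Lambda(t)+\int_{t_0}^t\mu$ is constant. If $K(t)^{+d(t)}\subseteq E_-(t)$ holds for $t=t_0$, then it holds on $[t_0,t_1]$.
\item Suppose instead that $d(t)+\Lambda(t)-\int_{t_0}^t\mu$ is constant. If $E_+(t)\subseteq K(t)^{-d(t)}$ holds for $t=t_0$, then it holds on $[t_0,t_1]$.
\end{enumerate}
\end{definition}

This combines the distance formulation of \cite{Son} with a relaxed constraint in the manner of \cite{GGI}; see also \cite{KK,KKP}. Smooth solutions of~\eqref{vpmcf} are weak solutions by the maximum principle. So are flat flows (Proposition~\ref{flat}). Our main theorem is the following.

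\begin{theorem}\label{main}
Let $E_0\subseteq\RR^{n+1}$ be a colliding region. Then there is a smooth solution $t\in(0,\tau]\mapsto E(t)$ of~\eqref{vpmcf} with the following properties.
\begin{enumerate}
\item\label{neck} As $t\to0$, $E(t)$ converges to $E_0$ in measure and in Hausdorff distance. Each collision point $p$ lies in $E(t)$, and
\[
   C^{-1}t^{1/3}\le\dist(p,\partial E(t))\le Ct^{1/3}.
\]
\item\label{unique} Every weak solution starting from $E_0$ satisfies $E_-(t)=\interior E(t)$ and $E_+(t)=E(t)$ for $0<t\le\tau$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{flat-theorem}
Let $t\in[0,T)\mapsto E(t)$ be a smooth solution of~\eqref{vpmcf}, and suppose that, as $t\to T$, the boundaries converge smoothly as immersions to the boundary of a colliding region $E(T)$. Continue the solution to $[0,T+\tau]$ by Theorem~\ref{main}. Then every flat flow starting from $E(0)$ coincides with $E(t)$ on $[0,T+\tau]$. In particular, the minimizing movement scheme converges on that interval without passing to a subsequence.
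\end{theorem}

The theorem can be applied repeatedly. Thus uniqueness persists up to any time before which the flow has only finitely many singular times, all of them collisions as in Definition~\ref{colliding}.

\begin{remark}\label{inside}
The boundary can also touch itself from the inside. The proofs use the boundedness of $E_0$ only to make volumes finite. If we measure volumes in a large ball and interchange inside and outside (which changes the signs of $\nu$, $H$ and $\Lambda$), they apply unchanged when the closure of the complement of $E_0$ satisfies conditions (1) and (2) of Definition~\ref{colliding}. We then say that $E_0$ is colliding from the inside.
\end{remark}

The hypotheses hold generically, as we show in Appendix~\ref{generic-section}.

\begin{proposition}\label{generic}
For a $C^\infty$-residual set of initial regions, the following is true. If the smooth solution of~\eqref{vpmcf} ceases to exist at a finite time $T$ while its curvature remains bounded, then it converges as $t\to T$ to a set that is colliding, either from the outside or from the inside.
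\end{proposition}

Theorem~\ref{main} will be deduced from a result about flows with prescribed forcing. If $f$ is a function on $M$ with small $C^1$ norm, let $E[f]$ be the set obtained from $E_0$ by displacing $M$ by $f\nu$. Near a collision point, this means the union of the two displaced bodies, which may overlap. The overlap has volume $O(\|f\|_\infty^{1+n/2})$, so
\begin{equation}\label{volume-f}
   |E[f]|=|E_0|+\int_M f+O(\|f\|_\infty^2).
\end{equation}
Given $\eta>0$ and $\tau>0$, let $\Ff$ be the set of continuous functions $\lambda:[0,\tau]\to[\lambda_0-\eta,\lambda_0+\eta]$, and let
\[
   E_{a,b}=E[a(V_0-4\eta)+b]\qquad(a,b\ge0).
\]

\begin{theorem}\label{forced}
Let $E_0$ be a colliding region. There are $\eta,\tau,d_0>0$ and, for all small $a+b>0$, regions $G_{a,b}$ with $E_{a,b}\subseteq G_{a,b}\subseteq E_{a,b}^{+(a+b)^2}$, such that the following hold.
\begin{enumerate}
\item\label{f1} For $\lambda\in\Ff$, the $\lambda$-flow $G^\lambda_{a,b}(t)$ starting from $G_{a,b}$ exists on $[0,\tau]$. There is a $\lambda$-flow $t\in(0,\tau]\mapsto F^\lambda(t)$ such that
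\[
   G^{\lambda_k}_{a_k,b_k}(t)\to F^\lambda(t)
\]
whenever $a_k+b_k\to0$ and $\lambda_k\to\lambda$ uniformly in $\Ff$. The convergence is smooth in space and locally uniform in $t\in(0,\tau]$. On compact subsets of $(0,\tau]$, the curvature of $\partial F^\lambda(t)$ and its derivatives are bounded independently of $\lambda$.
\item\label{f2} Assertion~\eqref{neck} of Theorem~\ref{main} holds for $F^\lambda$. As $t\to0$, the area of $\partial F^\lambda(t)$ tends to $P$ and its average mean curvature tends to $\lambda_0$, uniformly in $\lambda$.
\item\label{f3} If $m\ge0$ is a constant and $\lambda,\lambda+m\in\Ff$, then
\[
   |F^{\lambda+m}(t)|-|F^\lambda(t)|\le\tfrac54Pmt.
\]
\item\label{f4} If $F=F^\lambda(t)$ and $0\le d\le d_0$, then
\[
   |F^{+d}|\ge|F|+\tfrac34Pd,\qquad |F^{-d}|\le|F|-\tfrac34Pd.
\]
\end{enumerate}
\end{theorem}

We prove Theorem~\ref{forced} in Section~\ref{forced-section}.

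\begin{idea}
Suppose that $\Lambda$ differs from the integrated forcing of the smooth solution by at most $mt$, and that at some time it is larger by almost exactly $mt$. Lowering the forcing by $m$ gives an inner barrier, which by~\eqref{f3} has lost about $Pmt$ of volume. At that time, the weak solution contains a neighborhood of the barrier of width about $2mt$, and this adds about $2Pmt$. The volume constraint then forces $m=0$.

The real issue is~\eqref{f3}, since the curvature in the neck is unbounded and might amplify perturbations without limit. In a suitable moving frame, both sheets advance near a collision point. We therefore control perturbations by translation in time near the collision and by a normal displacement elsewhere, and we pay for the interpolation with a term that grows in time. This device is due to Hershkovits and White \cite{HW}, who used it at singularities of mean convex type; here it takes the form of a positive supersolution $W$ of the linearized equation. We must also show that the neck contributes little to the integral of $W$. For that we use a second supersolution, built from dilations about the collision point. The use of translations and dilations to rule out fattening goes back to \cite{BSS}, and the quantity $\ip{z}{\nu}+2tH$ underlying the second supersolution is familiar from star-shaped flows \cite{Smo}.
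\end{idea}

\begin{proof}[Proof of Theorem~\ref{main}]
We first construct the solution. For $\lambda\in\Ff$, let $\Phi(\lambda)(t)$ be the average mean curvature of $\partial F^\lambda(t)$, and let $\Phi(\lambda)(0)=\lambda_0$. By Theorem~\ref{forced}\,\eqref{f2}, we can decrease $\tau$ so that $|\Phi(\lambda)-\lambda_0|\le\eta/2$ for all $\lambda\in\Ff$. By~\eqref{f1} and~\eqref{f2}, the functions $\Phi(\lambda)$ are equicontinuous on $[0,\tau]$. A diagonal argument in~\eqref{f1} shows that $F^{\lambda_k}\to F^\lambda$ when $\lambda_k\to\lambda$, so $\Phi$ is continuous. By Schauder's theorem, $\Phi$ has a fixed point $\bar\lambda$. Then $E(t):=F^{\bar\lambda}(t)$ solves~\eqref{vpmcf}, hence is smooth in space and time, and it satisfies~\eqref{neck}. In particular, $|E(t)|=|E_0|$.

Now let $(E_-,E_+,\Lambda)$ be a weak solution starting from $E_0$, and put $\rho_0(t)=\Lambda(t)-\lambda_0t$.

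\begin{claim}\label{inner}
If $\eps>0$, then $E[\rho_0(t)+t(V_0-\eps)]\subseteq E_-(t)$ for all sufficiently small $t>0$.
\end{claim}

For small $r>0$, the set $K=E[-r]$ is a region, and $K^{+r}\subseteq E_-(0)$. Let $K(t)$ be its $\lambda_0$-flow. By Definition~\ref{weak},
\[
   K(t)^{+(r+\rho_0(t))}\subseteq E_-(t)
\]
for small $t$. The immersed parallel hypersurface at distance $r+\rho$ from $\partial K(t)$ is the normal graph over $M$ of a function that depends smoothly on $(t,\rho)$. At $t=0$, that function equals $\rho$, and its $t$-derivative is the normal velocity of $\partial K$, which is $V_0+O(r)$. Choosing $r$ small and then $t$ small proves the claim.

\begin{claim}\label{outer}
Suppose that $\lambda\in\Ff$ and that $D(t):=\int_0^t\lambda-\Lambda(t)\ge0$ on $[0,t_1]$. Then $E_+(t)\subseteq F^\lambda(t)^{-D(t)}$ for $0<t\le t_1$.
\end{claim}

Indeed, $E_0\subseteq G_{0,b}^{-b}$, so $E_+(t)\subseteq G^\lambda_{0,b}(t)^{-(b+D(t))}$. Now let $b\to0$.

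\begin{claim}\label{first-order}
$\rho_0(t)=o(t)$ as $t\to0$.
\end{claim}

Since $\int_MV_0=0$, Claim~\ref{inner} and~\eqref{volume-f} give
\[
   P(\rho_0(t)-\eps t)\le C(\rho_0(t)^2+t^2)
\]
for small $t$. As $\eps$ is arbitrary, $\limsup_{t\to0}\rho_0(t)/t\le0$. Hence for any $\eps\in(0,\eta)$, Claim~\ref{outer} applies on a short interval with $\lambda=\lambda_0+\eps$ and $D(t)=\eps t-\rho_0(t)$. By Theorem~\ref{forced}\,\eqref{f2}, $|F^\lambda(t)|\le|E_0|+2P\eps t$ for small $t$. Thus, by Theorem~\ref{forced}\,\eqref{f4},
\[
   |E_0|\le|E_+(t)|\le|E_0|+2P\eps t-\tfrac34PD(t).
\]
It follows that $\rho_0(t)\ge-2\eps t$ for small $t$, and Claim~\ref{first-order} is proved.

Let $\rho(t)=\Lambda(t)-\int_0^t\bar\lambda$. Then $\rho(t)=o(t)$, so we can choose $t_1>0$ such that
\[
   m:=\sup_{0<t\le t_1}\frac{|\rho(t)|}t<\frac\eta4
   \qquad\text{and}\qquad 2mt_1\le d_0 .
\]
Write $F_\pm=F^{\bar\lambda\pm m}$. By Claim~\ref{outer},
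\begin{equation}\label{upper}
   E_+(t)\subseteq F_+(t)^{-(mt-\rho(t))}\qquad(0<t\le t_1).
\end{equation}
For the opposite inclusion, let $s>0$ be small. By Claims~\ref{inner} and~\ref{first-order}, $E_-(s)$ contains $E[s(V_0-2\eta)]$, and hence contains $G_{s,0}^{+\eta s}$. Let $K_s(t)$, $s\le t\le t_1$, be the $(\bar\lambda-m)$-flow with $K_s(s)=G_{s,0}$. The function
\[
   d(t)=\eta s+\rho(t)-\rho(s)+m(t-s)\ge mt+\rho(t)+(\eta-2m)s
\]
is positive, so $K_s(t)^{+d(t)}\subseteq E_-(t)$. We now let $s\to0$ and apply Theorem~\ref{forced}\,\eqref{f1} to the forcing terms $\bar\lambda(s+\cdot)-m$, with $\bar\lambda$ extended by a constant beyond $\tau$. This gives
\begin{equation}\label{lower}
   \interior\big(F_-(t)^{+(mt+\rho(t))}\big)\subseteq E_-(t)\qquad(0<t\le t_1).
\end{equation}

Suppose that $m>0$, and choose $t\le t_1$ with $|\rho(t)|\ge\frac9{10}mt$. If $\rho(t)>0$, then by~\eqref{lower} and Theorem~\ref{forced}\,\eqref{f3},\,\eqref{f4},
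\[
   |E_-(t)|\ge|E(t)|-\tfrac54Pmt+\tfrac34\cdot\tfrac{19}{10}Pmt>|E_0|,
\]
which is impossible. If $\rho(t)<0$, then~\eqref{upper} gives $|E_+(t)|<|E_0|$ in the same way. Thus $m=0$. Now~\eqref{upper} and~\eqref{lower} say that
\[
   \interior E(t)\subseteq E_-(t)\subseteq E_+(t)\subseteq E(t),
\]
so~\eqref{unique} holds on $(0,t_1]$.

Finally, suppose that~\eqref{unique} holds on $(0,t_*)$. Let $K$ be a region contained in the interior of $E(t_*)$, or one containing $E(t_*)$ in its interior. Apply Definition~\ref{weak} to the flow of $K$ started at time $t_0<t_*$, and let $t_0\to t_*$. We find that $K\subseteq E_-(t_*)$ in the first case and that $E_+(t_*)\subseteq K$ in the second. Hence~\eqref{unique} holds at time $t_*$. Since $E(t_*)$ is a colliding region with no collision points, what we have proved applies to both of the weak solutions $E(t_*+\cdot)$ and $E_\pm(t_*+\cdot)$, which therefore agree for a short time. Thus~\eqref{unique} holds on all of $(0,\tau]$.
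\end{proof}

\begin{proof}[Proof of Theorem~\ref{flat-theorem}]
By Proposition~\ref{flat}, every sequence of time steps tending to $0$ has a subsequence that defines a weak solution starting from $E(0)$. The argument in the preceding paragraph shows that this weak solution agrees with $E(t)$ on $[0,T]$. By Theorem~\ref{main}, it agrees with $E(t)$ on $[T,T+\tau]$. By the definition of $E_\pm$ in Proposition~\ref{flat}, the discrete solutions then converge in measure to $E(t)$ for each $t$.
\end{proof}

\section{Forced flows open a unique neck}\label{forced-section}

This section contains the proof of Theorem~\ref{forced}. The letters $c$ and $C$ denote positive constants depending only on $E_0$. We will decrease $\tau$, and the allowed size of $a+b$, finitely many times without comment. Near each collision point $p$, we use the coordinates $z=(x,y)$ of Definition~\ref{colliding} in a small ball $\BB(p,r_0)$, and we write
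\[
   w=\tfrac12(y_++y_-),\qquad g=\tfrac12(y_+-y_-).
\]
Fix a smooth function $\psi$ that equals $|z-p|^2$ in each $\BB(p,r_0)$, is positive elsewhere, and is constant outside a compact set.

We need two smooth, compactly supported vector fields. The first, $Y$, is constant in each $\BB(p,r_0)$ and satisfies
\begin{equation}\label{Y}
   V_0+\ip Y\nu\ge8\eta\quad\text{on $M$}
\end{equation}
for some $\eta>0$. This defines $\eta$. To construct $Y$, take near $p$ the vertical vector for which $V_0+\ip Y\nu$ has the same value at $p_+$ and $p_-$; that value is positive by Definition~\ref{colliding}\,(2). Elsewhere, take a large multiple of an extension of $\nu$, and patch with a partition of unity.

The second vector field, $X$, is given in $\BB(p,r_0)$ by
\[
   X(x,y)=(x,\;y+x\cdot Dw-w).
\]
On the two sheets, $\ip X\nu=(x\cdot Dg-g)/\sqrt{1+|Dy_\pm|^2}\ge c|x|^2$. Patching with an extension of $\nu$, we can arrange that
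\begin{equation}\label{X}
   \ip X\nu\ge c\psi\ \text{ on $M$},\qquad |X|+|DX-I|\le C\sqrt\psi\ \text{ on $\RR^{n+1}$}.
\end{equation}

\begin{lemma}\label{rounding}
For small $\sigma=a+b>0$, there is a nonempty class of regions $G$, the \textbf{roundings} of $E_{a,b}$, with the following properties.
\begin{enumerate}
\item $E_{a,b}\subseteq G\subseteq E_{a,b}^{+\sigma^2}$, and $G$ coincides with $E_{a,b}$ outside the balls $\BB(p,C\sqrt\sigma)$. The interior of $G$ contains $\BB(p,r_0)\cap\{|x|\le c\sqrt\sigma\}$.
\item On $\partial G$, we have $\lambda_0-H+\ip Y\nu\ge7\eta$ and $\ip{X+aY}\nu\ge c_1\psi$, where $c_1>0$ depends only on $E_0$.
\item Any two roundings with $a+b\le\sigma$ are joined by a piecewise smooth path of such roundings along which the integral of the maximum normal speed is at most $C\sqrt\sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $f=a(V_0-4\eta)+b$. By~\eqref{Y}, $f+a\ip Y\nu\ge c\sigma$. On the displaced hypersurface, $\lambda_0-H+\ip Y\nu\ge8\eta-O(\sigma)$. Moreover, by~\eqref{X}, the value of $\ip{X+aY}\nu$ at the point corresponding to $q\in M$ is
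\begin{equation}\label{Z-initial}
  \big(\ip X\nu+f+a\ip Y\nu\big)(q)+O\big(\sigma\sqrt{\psi(q)}+\sigma^2\big)\ge c(\psi+\sigma).
\end{equation}

Near $p$, the displaced sheets are graphs of functions $\hat y_\pm=y_\pm+O(\sigma)$, with the error measured in $C^2$. Since $f(p_+)+f(p_-)$ is comparable to $\sigma$, the uniformly convex function $\hat y_+-\hat y_-$ has a minimum comparable to $-\sigma$. Thus the sheets cross transversally along a sphere $\Gamma$ on which both $|x|$ and $|D(\hat y_+-\hat y_-)|$ are comparable to $\sqrt\sigma$.

Let $u_1=\hat y_+-y$ and $u_2=y-\hat y_-$, so that $E_{a,b}=\{\min(u_1,u_2)\le0\}$ near $p$. Fix a smooth even function $\Theta$ with $\Theta(s)=|s|$ for $|s|\ge1$ and $\Theta''>0$ on $(-1,1)$. For $0<\kappa\le\sigma^2$, define $G$ near $p$ to be $\{u\le0\}$, where
\[
   u=\frac{u_1+u_2}2-\kappa\,\Theta\Big(\frac{u_1-u_2}{2\kappa}\Big).
\]
This changes the boundary only within distance $C\kappa/\sqrt\sigma$ of $\Gamma$, and (1) follows. On the new part of the boundary, $Du=\omega_1Du_1+\omega_2Du_2$ with $\omega_i\ge0$ and $\omega_1+\omega_2=1$. Hence $c\sqrt\sigma\le|Du|\le2$, and the second inequality in (2) follows from~\eqref{Z-initial} when $\kappa$ is small. Also
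\[
   |Du|\,H=\sum_i\omega_i\tr_{\partial G}D^2u_i-\frac{\Theta''}{4\kappa}\,\big|(Du_1-Du_2)^\top\big|^2 .
\]
For fixed $(a,b)$, the last factor is bounded below because $Du_1$ and $Du_2$ are independent along $\Gamma$. Consider a sequence of points of the new part with $\kappa\to0$. After passing to a subsequence, either $H\to-\infty$, or one $\omega_i$ tends to $1$. In the latter case, $\nu$ tends to the normal of one sheet and $\limsup H$ is at most the mean curvature of that sheet. Thus the first inequality in (2) also holds for small $\kappa$. By compactness, both hold for $\kappa\le\kappa_0(\sigma)$, where $0<\kappa_0(\sigma)\le\sigma^2$ and $\kappa_0$ is nondecreasing. These $G$ are the roundings.

To prove (3), first decrease $\kappa$ in both roundings to a common value; this costs at most $C\sigma^{3/2}$. Then interpolate $(a,b)$ linearly. If the sums $a+b$ at the two ends are $\sigma'$ and $\sigma''$, the lower bound on $|Du|$ shows that this costs at most
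\[
   C\int_0^1\frac{\sigma'+\sigma''}{\sqrt{(1-\theta)\sigma'+\theta\sigma''}}\,d\theta\le C\sqrt\sigma.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{forced}]
\setcounter{claim}{0}
Let $G_{a,b}$ be any rounding of $E_{a,b}$. We prove estimates that hold for every rounding $G$ and every $\lambda\in\Ff$. Let $G(t)$ be the $\lambda$-flow of $G$, defined on the largest subinterval of $[0,\tau]$ on which it is smooth and embedded. Let $M(t)=\partial G(t)$ and
\[
   \ell=\ell(t)=\sqrt\sigma+t^{1/3}.
\]

\begin{claim}\label{hole}
For each collision point $p$, we have $p\in G(t)$ and
\begin{equation}\label{thin}
   \BB(p,r_0)\setminus\interior G(t)\subseteq\{|y|\le C(|x|^2+\sigma+t)\}.
\end{equation}
Furthermore, $\psi\ge c\ell^2$ on $M(t)$.
\end{claim}

The set $E_0$ contains two balls tangent at $p$, and we may assume that their radius is much larger than $r_0$. By the maximum principle, $G(t)$ contains the concentric balls whose radii are smaller by $C(\sigma+t)$. This gives~\eqref{thin}. Now consider the hourglass
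\[
   K(t)=\{|y|\le\beta,\ |x|\le s+y^2/\beta\},\qquad
   s=(c_0^3\sigma^{3/2}+c_2t)^{1/3},\quad\beta=C_0s^2 .
\]
Choose $c_0$ so that $K(0)\subseteq\interior G$ for small $\sigma$, using Lemma~\ref{rounding}\,(1). Then choose $C_0$ large, and let $c_2=1/(4C_0)$. For small $s$, we have $\beta\le s$, $t\le s^2$ and $\sigma\le s^2/c_0^2$. So by~\eqref{thin}, all points of $\BB(p,r_0)$ with $|x|\le2s$ and $|y|\ge\beta$ are interior to $G(t)$. These include the top and bottom of $K(t)$. On the side of $K(t)$, the profile has slope at most $2$, so
\[
   H\le\frac ns-\frac1{6\beta},
\]
whereas the normal velocity is at most $s'=1/(12\beta)$. For small $s$, the velocity is thus strictly less than $\lambda-H$. Hence $K(t)$ cannot touch $M(t)$ for a first time, and it remains in the interior of $G(t)$. Therefore $|x|\ge s\ge c\ell$ on $M(t)\cap\BB(p,r_0)$. This proves Claim~\ref{hole}.

Let $\Ll=\partial_t-\Delta-|A|^2$, where $\partial_t$ is the derivative along normal trajectories. On a $\lambda$-flow, $(\partial_t-\Delta)z=\lambda\nu$, $\Ll\nu=0$, and $\Ll H=-\lambda|A|^2$. Consequently, for any vector field $Q$ on $\RR^{n+1}$,
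\begin{equation}\label{LQ}
  \Ll\ip Q\nu=\ip{\lambda D_\nu Q-\tr_{M(t)}D^2Q}\nu-2\sum_{i,j}A_{ij}\ip{D_{e_i}Q}{e_j}.
\end{equation}
Define
\[
   W=\lambda_0-2\eta-H+\ip Y\nu+C_1t,\qquad Z=\ip{X+aY}\nu .
\]

\begin{claim}\label{supersolutions}
If $C_1$ is large, then
\[
   \Ll W\ge0,\qquad W\ge5\eta,\qquad Z\ge c\psi,\qquad -\frac Z{2t}\le H\le C.
\]
\end{claim}

Since $\lambda\ge\lambda_0-\eta$, equation~\eqref{LQ} gives
\[
   \Ll W\ge(\eta-C_1t)|A|^2-C|A|-C+C_1.
\]
This is nonnegative if $C_1$ is large and $\tau\le\eta/(2C_1)$. Initially $W\ge5\eta$, so this remains true. In particular, $H\le C$.

Next let $R=Z-c_1\psi+C_2t$, which is nonnegative at $t=0$. By~\eqref{X}, and because $DY=0$ near the collision points, $|D(X+aY)-I|\le C\sqrt\psi$. Also $|(\partial_t-\Delta)\psi|\le C$. Thus
\[
   \Ll R\ge-2H+(c_1\psi-C_2t)|A|^2-C\sqrt\psi\,|A|-C+C_2 .
\]
Since $\psi\ge ct^{2/3}$ by Claim~\ref{hole}, for any given $C_2$ we can decrease $\tau$ so that $(C_2+2|\lambda|)t\le c_1\psi/2$. Then
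\[
   \Ll R\ge-2H+2|\lambda|t|A|^2+C_2-C',
\]
where $C'$ does not depend on $C_2$. As $H\le C$, a large $C_2$ makes both $\Ll R$ and
\[
   \Ll(R+2tH)=\Ll R+2H-2\lambda t|A|^2
\]
nonnegative. Hence $R\ge0$ and $R+2tH\ge0$. It follows that $Z\ge c_1\psi/2$ and $Z+2tH\ge0$, which proves Claim~\ref{supersolutions}.

\begin{claim}\label{smooth}
The flow exists on $[0,\tau]$. For $t\ge t_1>0$, the curvature of $M(t)$ and its derivatives are bounded above, and the width of a tubular neighborhood of $M(t)$ is bounded below, independently of $G$ and $\lambda$.
\end{claim}

We argue as in \cite{EH}. For $t\ge t_0\ge0$, we have $2\zeta\le Z\le C$, where $\zeta=c\ell(t_0)^2>0$. Also
\[
  (\partial_t-\Delta)|A|\le|A|^3+C|A|^2,\qquad(\partial_t-\Delta)Z\ge|A|^2Z-C(1+|A|).
\]
So at a positive spatial maximum of $v=|A|/(Z-\zeta)$,
\[
   \partial_tv\le v\Big(-\frac{\zeta|A|^2}{Z-\zeta}+C_\zeta(1+|A|)\Big)\le-c_\zeta v^3+C_\zeta' .
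\]
Thus $|A|^2\le C_\zeta''(1+(t-t_0)^{-1})$. The usual derivative estimates follow; they involve only a bound for $|\lambda|$, because $\lambda$ is constant in space. If two adjacent sheets of $M(t)$ came very close, their normals would be nearly opposite, contradicting $Z\ge2\zeta$. Taking $t_0=0$ shows that the flow continues to time $\tau$, and taking $t_0=t_1/2$ gives the uniform bounds. This proves Claim~\ref{smooth}.

\begin{claim}\label{sheets}
There is a constant $L$ such that $|A|\le C/\sqrt\psi$ at all points of $M(t)$ where $\psi\ge L^2\ell^2$. Moreover, $\dist(p,M(t))\le C\ell$ for each collision point $p$.
\end{claim}

Outside any fixed neighborhood of the collision points, the curvature bound follows from Lemma~\ref{local}, applied in balls of a fixed radius. Near $p$, the two sheets are close together, and we must first show that they stay separated.

Let $r=|x|$ satisfy $\frac12L\ell\le r\le r_1$, and let $q=(x,w(x))$. Let $\Pi$ be the tangent plane to the graph of $w$ at $q$, and use coordinates $(\xi,\upsilon)\in\Pi\times\RR$ centered at $q$. Put $\alpha=\gamma r$ and $k=1/(\gamma r^2)$. We choose $\gamma$ small, then $L$ large and $r_1$ small. Recall that $g\ge c|x|^2$, that the graph of $w$ deviates from $\Pi$ by $O(\gamma^2r^2)$ over $\{|\xi|\le\alpha\}$, and that $G$ is within distance $C\sigma$ of $E_0$. Hence the cylinder $\{|\xi|\le\alpha,\ |\upsilon|\le\pi/(2k)\}$ is at distance at least $\gamma r^2$ from $G$. Inside it, consider the sets
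\[
  \Omega(t')=\Big\{\phi\le\frac{k\alpha}2-2k^2t'\Big\},\qquad
  \phi=-\log\cos(k\upsilon)+\frac{k|\xi|^2}{2\alpha},
\]
whose profile is modeled on the grim reaper. Writing $s=|\xi|/\alpha\le1$ and $J=\tan(k\upsilon)$, we have on $\partial\Omega(t')$
\[
   |D\phi|\,H\le\frac{nk}\alpha+k^2\,\frac{s^2(1+J^2)}{s^2+J^2}\le2k^2,
\]
since $k\alpha=1/r\ge n$. Thus $\Omega$ shrinks at least as fast as mean curvature flow, so its distance from $G(t')$ decreases at a rate of at most $|\lambda|$. Now
\[
   t\le\ell^3\le\frac{\gamma^2r^3}8=\frac\alpha{8k}\qquad\text{and}\qquad t\sup|\lambda|<\gamma r^2 .
\]
It follows that for all $t'\le t$, the set $\Omega(t')$ contains the disk $\Pi\cap\BB(q,\alpha/2)$ and is disjoint from $G(t')$. In particular $q\notin G(t)$, and taking $r=L\ell$ proves the second assertion.

The disk divides $\BB(q,\alpha/2)$ into two halves. During $[0,t]$, the part of $M(\cdot)$ in each half is properly embedded in the whole ball. At time $0$, it lies in a single graph with slope $O(r)$ and bounded curvature. Since $t\le r^3$, Lemma~\ref{local} applies to each part and gives $|A|\le C/r$ in $\BB(q,\alpha/4)$. By~\eqref{thin}, that ball contains all the points of $M(t)\cap\BB(p,r_0)$ lying over $x$, and $r$ is comparable to $\sqrt\psi$ at those points. This proves Claim~\ref{sheets}.

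For fixed $r>0$, Claim~\ref{sheets} bounds both the curvature and the speed of the flow in $\{\psi\ge r^2\}$ when $t+\sigma$ is small. Consequently:
\begin{equation}\label{graph}
\parbox{0.82\textwidth}{Outside any neighborhood of the collision points, $M(t)$ is a normal graph over $M$ whose $C^2$ norm stays bounded and whose $C^1$ norm tends to $0$ as $t+\sigma\to0$, uniformly in $G$ and $\lambda$.}
\end{equation}

\begin{claim}\label{small}
If $\sigma\le t^{2/3}$ and $L\ell\le r\le r_0/2$, then
\[
   \int_{M(t)\cap\BB(p,r)}(1+|H|)\le Cr^{n-1}.
\]
\end{claim}

Let $\chi$ be a cutoff function that equals $1$ on $\BB(p,r)$ and is supported in $\BB(p,2r)$, with $|D\chi|\le C/r$. By the divergence theorem and~\eqref{thin},
\[
   \int_{M(t)\cap\BB(p,r)}Z\le-\int_{G(t)^c}\operatorname{div}\big(\chi(X+aY)\big)
   \le C\,|\BB(p,2r)\setminus G(t)|\le Cr^{n+2}.
\]
Since $Z\ge c\psi\ge c\ell^2$, the area of $M(t)$ in $\BB(p,L\ell)$ is at most $C\ell^n$. By Claim~\ref{supersolutions}, the integral of $|H|$ over that ball is at most $C\ell^n+C\ell^{n+2}/t$, which is at most $C\ell^{n-1}$ because $\ell^3\le8t$. Likewise, the area of $M(t)$ in a dyadic annulus of radius $\varrho\ge L\ell$ is at most $C\varrho^n$, and there $|H|\le C/\varrho$ by Claim~\ref{sheets}. Since $n\ge2$, summing over the annuli proves Claim~\ref{small}.

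In particular, $\int_{M(t)}W\le C$ when $\sigma\le t^{2/3}$.

We can now prove the four assertions. Consider a smooth family of roundings $G_\theta$ and forcing terms $\lambda_\theta\in\Ff$. The normal variation $\varphi$ of the corresponding flows satisfies $\Ll\varphi=\partial_\theta\lambda_\theta$. By Claim~\ref{supersolutions} and the maximum principle,
\begin{equation}\label{jacobi}
   |\varphi|\le\big(\sup|\varphi(\cdot,0)|+t\sup|\partial_\theta\lambda_\theta|\big)\frac W{5\eta}.
\end{equation}
Integrate over $M(t)$ and along the path given by Lemma~\ref{rounding}\,(3). For any two roundings with $a+b\le\sigma\le t^{2/3}$, and any $\lambda,\tilde\lambda\in\Ff$, we obtain
\[
   \big|G^\lambda(t)\,\triangle\,\tilde G^{\tilde\lambda}(t)\big|\le C\big(\sqrt\sigma+t\sup|\lambda-\tilde\lambda|\big).
\]
Together with Claim~\ref{smooth}, this proves~\eqref{f1}. The preceding estimates pass to the limit, and hold for $F^\lambda$ with $\sigma=0$.

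The first statement of~\eqref{f2} follows from~\eqref{graph} and Claims~\ref{hole} and~\ref{sheets}. By Claim~\ref{small}, the balls $\BB(p,r)$ contribute at most $Cr^{n-1}$ to the area and to the total mean curvature. Away from those balls, the area measure and the mean curvature converge weakly by~\eqref{graph}. This proves the rest of~\eqref{f2}.

To prove~\eqref{f3}, fix $G$ and let $\lambda_\theta=\lambda+\theta$ for $0\le\theta\le m$. Then $\Ll\varphi=1$, $\varphi(\cdot,0)=0$, and $|\varphi|\le tW/(5\eta)$. Fix a small $r>0$. For small $t+\sigma$, we have $|A|\le C_r$ and $\varphi\le C_rt$ on $\{\psi\ge r^2\}$. Let $\chi\ge0$ be a smooth function that equals $1$ on $\{\psi\le r^2\}$ and vanishes on $\{\psi\ge4r^2\}$. On $\{\psi\ge r^2\}$,
\[
   \Ll\big(t(\tfrac98+C_r\chi)\big)\ge\tfrac98-C_r't\ge1
\]
for small $t$. By the maximum principle, $\varphi\le\frac98t$ where $\psi\ge4r^2$. Using~\eqref{graph} and Claim~\ref{small}, we conclude that for $\sigma\le t^{2/3}$,
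\[
   \frac d{d\theta}|G^{\lambda+\theta}(t)|=\int_{M(t)}\varphi\le\tfrac98t\,(P+o(1))+Ctr^{n-1}.
\]
The right side is at most $\frac54Pt$ if we choose $r$ small and then $\tau$ small. Integrating in $\theta$ and letting $\sigma\to0$ gives~\eqref{f3}.

Finally, choose $r$ so that $M\cap\{\psi\ge r^2\}$ has area greater than $\frac78P$. By~\eqref{graph}, for small $\tau$ the corresponding part of $\partial F^\lambda(t)$ has bounded curvature and a tubular neighborhood of fixed width that does not meet the rest of $\partial F^\lambda(t)$. Computing volumes in that neighborhood gives~\eqref{f4}.
\end{proof}

\begin{remark}
The assumption $n\ge2$ enters through Claim~\ref{small}, which shows that the total mean curvature of the neck is $O(t^{(n-1)/3})$. In the plane, each collision changes the total curvature by $-2\pi$, so the forcing term jumps and the argument above does not apply.
\end{remark}

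\appendix
\renewcommand{\thetheorem}{\thesection\arabic{theorem}}

\section{Flat flows are weak solutions}
\setcounter{theorem}{0}

Let $\sd_S$ be the signed distance to $\partial S$, negative in $S$. Given a time step $h>0$, let $E^h_0=E_0$ and let $E^h_k$ be a minimizer of
\[
   \operatorname{Per}(E)+\frac1h\int_E\sd_{E^h_{k-1}}+\frac1{\sqrt h}\big||E|-|E_0|\big|.
\]
Put $E^h(t)=E^h_{\lfloor t/h\rfloor}$. A \textbf{flat flow} is a limit in measure of $E^h(\cdot)$ along a sequence $h\to0$. We use the following facts from \cite[Section~3]{MSS}, which hold on every bounded time interval for small $h$.
\begin{enumerate}
\item[(a)] The sets $E^h(t)$ lie in a fixed ball, and $|E^h(t)|\to|E_0|$.
\item[(b)] $E^h_k\triangle E^h_{k-1}$ lies within distance $C\sqrt h$ of $\partial E^h_{k-1}$.
\item[(c)] The set $E^h_k$ almost minimizes perimeter. In particular, its boundary is $C^2$ near any point at which it is touched from one side by a smooth hypersurface. At such points, $h^{-1}\sd_{E^h_{k-1}}=\lambda^h_k-H$, where $\lambda^h_k$ is a constant.
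\item[(d)] $\sum_kh(\lambda_k^h)^2\le C$.
\end{enumerate}

\begin{proposition}\label{flat}
Every sequence $h\to0$ has a subsequence along which $\sum_{1\le k\le t/h}h\lambda^h_k$ converges locally uniformly to a continuous function $\Lambda(t)$. Let $E_-(t)$ be the set of points having a neighborhood contained in $E^h(t)$ for all small $h$ in the subsequence. Let $E_+(t)^c$ be the set of points having a neighborhood disjoint from $E^h(t)$ for all such $h$. Then $(E_-,E_+,\Lambda)$ is a weak solution.
\end{proposition}

\begin{proof}
The first assertion follows from (d), and the volume inequalities follow from (a) and Fatou's lemma. We verify condition (2) of Definition~\ref{weak}. Condition (3) is proved in the same way, using complements.

Extend $K(\cdot)$ slightly beyond $t_1$. Write $K_j=K(t_0+jh)$ and $\mu_j=\mu(t_0+jh)$. Let $S_j$ and $\lambda_j$ be the set and the constant at step $\lfloor t_0/h\rfloor+j$, and let $\delta_j=\dist(K_j,S_j^c)$. By compactness, $\delta_0\ge d(t_0)-o(1)$ as $h\to0$.

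Suppose that $\delta_{j-1}\ge\frac12\min d$. By (b), $\delta_j\ge\frac14\min d$ for small $h$. Choose $q\in\partial K_j$ and $z\in\partial S_j$ with $z-q=\delta_j\nu(q)$. The translate of $K_j$ by $z-q$ touches $\partial S_j$ at $z$ from the inside. Thus $H_{S_j}(z)\le H_{K_j}(q)$, and by (c),
\[
   \sd_{S_{j-1}}(z)\ge h\big(\lambda_j-H_{K_j}(q)\big).
\]
On the other hand, following $q$ backward along the flow gives
\[
   \sd_{S_{j-1}}(z)\le\dist(z,K_{j-1})-\delta_{j-1}
   \le\delta_j-\delta_{j-1}+h\big(\mu_j-H_{K_j}(q)\big)+o(h).
\]
Hence $\delta_j-\delta_{j-1}\ge h(\lambda_j-\mu_j)-o(h)$, uniformly in $j$. By induction, $\delta_j\ge d(t_0+jh)-o(1)$ throughout the interval. Letting $h\to0$ gives $K(t)^{+d(t)}\subseteq E_-(t)$.
\end{proof}

\section{A local curvature estimate}
\setcounter{theorem}{0}

For $\lambda=0$, the following lemma is a form of the pseudolocality theorem of Chen and Yin \cite{CY}. We include the standard blow-up proof (compare \cite{Whi}) because we need a forcing term.

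\begin{lemma}\label{local}
There are $\delta,C>0$, depending only on $n$, with the following property. Let $N(t)$, $0\le t\le T\le\delta^2R^2$, be smooth hypersurfaces that are properly embedded in $\BB(0,R)$ and move with normal velocity $\lambda(t)-H$, where $|\lambda|\le1/R$. Suppose that $N(0)$ has $|A|\le1/R$ and is contained in a $\delta$-Lipschitz graph. Then $|A|\le C/R$ in $\BB(0,R/2)$.
\end{lemma}

\begin{proof}
Take $R=1$, and suppose that the lemma fails along a sequence with $\delta_j\to0$ and $C_j\to\infty$. Choose $(z_j,t_j)$ to maximize $(\frac34-|z|)|A|$, and rescale parabolically about $(z_j,t_j)$ so that $|A|=1$ there. The rescaled flows have $|A|\le2$ on balls whose radii tend to infinity. Their forcing terms and their initial curvatures tend to $0$. By the local maximum principle for $|A|^2$, the rescaled time from $0$ to $t_j$ is bounded below. Thus a subsequence converges smoothly to a complete mean curvature flow that is not flat.

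Now apply the localized monotonicity formula \cite[Chapter~4]{Eck} to the original flows, with the cutoff
\[
   \big(1-64(|z-z_j|^2+(2n+1)t)\big)_+^3 .
\]
This is a subsolution of the heat equation on $N(t)$ because $|\lambda|\le1$. The forcing term changes the formula by a factor of at most $e^{t/4}$. At time $0$, all Gaussian areas are at most $(1+\delta_j^2)^{n/2}$, and $t_j\to0$. Hence all Gaussian density ratios of the limit flow are at most $1$. The limit is therefore flat, a contradiction.
\end{proof}

\section{Generic collisions}\label{generic-section}

\begin{proof}[Proof of Proposition~\ref{generic}]
Regard~\eqref{vpmcf} as a flow of immersions $z(\cdot,t)$. If the curvature is bounded up to time $T$, the immersed flow extends smoothly past $T$. The normal variation $\varphi$ of a family of immersed solutions satisfies
\[
   \Ll\varphi=\frac1{\area M(t)}\int_{M(t)}(H^2-|A|^2-\overline HH)\varphi .
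\]
The right side is a bounded operator on $L^2$, so the adjoint equation has the backward uniqueness property \cite{LM}. Hence $\varphi(\cdot,0)\mapsto\varphi(\cdot,t)$ has dense range in $L^2$ for each $t$. Applying this at time $t-\eps$, using parabolic smoothing, and letting $\eps\to0$, we see that the range is dense in $C^1$. We can therefore prescribe the $1$-jets of $\varphi(\cdot,t)$ at any finite set of points.

By parametric transversality, the following holds for a residual set of initial immersions. Every solution with $q\ne q'$ and $t>0$ of
\[
   z(q,t)=z(q',t),\qquad\nu(q,t)=-\nu(q',t)
\]
is nondegenerate; this is a system of $2n+1$ equations in $2n+1$ unknowns. Furthermore, no third point is mapped to $z(q,t)$, since that would add $n+1$ equations and only $n$ unknowns. In terms of the vertical gap between the two sheets, nondegeneracy means that the time derivative is nonzero and the spatial Hessian is invertible.

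At the first time $T$ at which embeddedness is lost, every multiple point involves two adjacent sheets with opposite normals. Thus there are finitely many multiple points, and each is a nondegenerate double point. The gap is positive for $t<T$, so its Hessian is positive definite and its time derivative is negative. These are conditions (1) and (2) of Definition~\ref{colliding}. At a contact from the outside, they give $2\overline H(T)>\Delta(y_+-y_-)(0)>0$. At a contact from the inside, they give $\overline H(T)<0$. Hence all the contacts at time $T$ are on the same side.
\end{proof}

\begin{thebibliography}{BCCN}

\bibitem[BSS]{BSS} G.~Barles, H.~M.~Soner and P.~E.~Souganidis, \emph{Front propagation and phase field theory}, SIAM J. Control Optim. \textbf{31} (1993).

\bibitem[BCCN]{BCCN} G.~Bellettini, V.~Caselles, A.~Chambolle and M.~Novaga, \emph{The volume preserving crystalline mean curvature flow of convex sets in $\RR^N$}, J. Math. Pures Appl. \textbf{92} (2009).

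\bibitem[BP]{BP} G.~Bellettini and M.~Paolini, \emph{Two examples of fattening for the curvature flow with a driving force}, Rend. Lincei Mat. Appl. \textbf{5} (1994).

\bibitem[CY]{CY} B.-L.~Chen and L.~Yin, \emph{Uniqueness and pseudolocality theorems of the mean curvature flow}, Comm. Anal. Geom. \textbf{15} (2007).

\bibitem[Eck]{Eck} K.~Ecker, \emph{Regularity theory for mean curvature flow}, Birkh\"auser, 2004.

\bibitem[EH]{EH} K.~Ecker and G.~Huisken, \emph{Interior estimates for hypersurfaces moving by mean curvature}, Invent. Math. \textbf{105} (1991).

\bibitem[ES]{ES} J.~Escher and G.~Simonett, \emph{The volume preserving mean curvature flow near spheres}, Proc. Amer. Math. Soc. \textbf{126} (1998).

\bibitem[FJM]{FJM} N.~Fusco, V.~Julin and M.~Morini, \emph{Stationary sets and asymptotic behavior of the mean curvature flow with forcing in the plane}, arXiv:2004.07734.

\bibitem[GGI]{GGI} Y.~Giga, S.~Goto and H.~Ishii, \emph{Global existence of weak solutions for interface equations coupled with diffusion equations}, SIAM J. Math. Anal. \textbf{23} (1992).

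\bibitem[HW]{HW} O.~Hershkovits and B.~White, \emph{Nonfattening of mean curvature flow at singularities of mean convex type}, Comm. Pure Appl. Math. \textbf{73} (2020).

\bibitem[Hui]{Hui} G.~Huisken, \emph{The volume preserving mean curvature flow}, J. Reine Angew. Math. \textbf{382} (1987).

\bibitem[JN1]{JN1} V.~Julin and J.~Niinikoski, \emph{Consistency of the flat flow solution to the volume preserving mean curvature flow}, arXiv:2206.05002.

\bibitem[JN2]{JN2} V.~Julin and J.~Niinikoski, \emph{Stationary sets of the mean curvature flow with a forcing term}, arXiv:2011.13666.

\bibitem[KK]{KK} I.~Kim and D.~Kwon, \emph{Volume preserving mean curvature flow for star-shaped sets}, arXiv:1808.04922.

\bibitem[KKP]{KKP} I.~Kim, D.~Kwon and N.~Po\v{z}\'ar, \emph{On volume-preserving crystalline mean curvature flow}, arXiv:2012.13839.

\bibitem[Koo]{Koo} Y.~Koo, \emph{A fattening principle for fronts propagating by mean curvature plus a driving force}, Comm. Partial Differential Equations \textbf{24} (1999).

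\bibitem[Kuc]{Kuc} G.~C.~Kuczynski, \emph{Self-diffusion in sintering of metallic particles}, Trans. AIME \textbf{185} (1949).

\bibitem[Lau]{Lau} T.~Laux, \emph{Weak-strong uniqueness for volume-preserving mean curvature flow}, arXiv:2205.13040.

\bibitem[LM]{LM} J.-L.~Lions and B.~Malgrange, \emph{Sur l'unicit\'e r\'etrograde dans les probl\`emes mixtes paraboliques}, Math. Scand. \textbf{8} (1960).

\bibitem[MS]{MS} U.~F.~Mayer and G.~Simonett, \emph{Self-intersections for the surface diffusion and the volume-preserving mean curvature flow}, Differential Integral Equations \textbf{13} (2000), 1189--1199.

\bibitem[MZ]{MZ} R.~Mori and L.~Zhang, \emph{On mean curvature flow with driving force starting as singular initial hypersurface}, arXiv:1712.09590.

\bibitem[MSS]{MSS} L.~Mugnai, C.~Seis and E.~Spadaro, \emph{Global solutions to the volume-preserving mean-curvature flow}, Calc. Var. Partial Differential Equations \textbf{55} (2016); arXiv:1502.07232.

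\bibitem[Nev]{Nev} L.~Neville, \emph{Coalescence via mean curvature flow}, arXiv:2612.06000.

\bibitem[Smo]{Smo} K.~Smoczyk, \emph{Starshaped hypersurfaces and the mean curvature flow}, Manuscripta Math. \textbf{95} (1998).

\bibitem[Son]{Son} H.~M.~Soner, \emph{Motion of a set by the curvature of its boundary}, J. Differential Equations \textbf{101} (1993).

\bibitem[Whi]{Whi} B.~White, \emph{A local regularity theorem for mean curvature flow}, Ann. of Math. \textbf{161} (2005).

\end{thebibliography}

\end{document}
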